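\documentclass[english,notitlepage]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\T}{\mathcal T}
\newcommand{\bT}{\mathbf T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fN}{\mathfrak N}
\newcommand{\norm}[1]{\left\|#1\right\|}
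\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ss}{SS}
\DeclareMathOperator{\CC}{CC}

\begin{document}
\title[Sharp sup-norm exponents over function fields]{Sharp sup-norm exponents for Hecke--Maass forms of higher rank over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a division algebra or a matrix algebra of degree $n$ over $\mathbb F_q(T)$, in characteristic greater than $n$. We bound Hecke--Maass forms on $D^\times$ in the spectral aspect. On the analogue of $\SL(n,\mathbb C)/\mathrm{SU}(n)$ we show that the exponent in Sarnak's convex bound can be halved, up to an error $O_n(1/\log q)$, and that base change forms attain the halved exponent. For large $q$ this determines the sup-norm exponent, to within any given $\varepsilon$, on compact quotients of every rank. For $n=2$ it says that the analogue of the Rudnick--Sarnak lower bound is sharp. We also save a fixed proportion of the convex exponent on the analogue of $\SL(n,\mathbb R)/\mathrm{SO}(n)$, $n\ge3$, and for microlocalized vectors.
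\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a closed Riemannian manifold of dimension $d$, an $L^2$-normalized Laplace eigenfunction $\phi$ with eigenvalue $\lambda$ is $O(\lambda^{(d-1)/4})$ \cite{Ho}. If the manifold is locally symmetric of rank $r$ and $\phi$ is an eigenfunction of all invariant differential operators, Sarnak \cite{Sar} improved this to the \emph{convex bound}
\begin{equation}\label{eq:convex}
\norm{\phi}_\infty\ll N^{1/2},\qquad N:=\lambda^{(d-r)/2},
\end{equation}
where $N$ is the size of the Plancherel density at a regular spectral parameter. On non-compact quotients the same bound holds on compact subsets. For Hecke eigenfunctions on arithmetic surfaces, Iwaniec and Sarnak \cite{IS} replaced $1/2$ by $5/12+\varepsilon$. Power savings were later obtained for $\mathrm{PGL}(n,\mathbb R)$ by Blomer and Maga \cite{BM}, for $\mathrm{PGL}(n,\mathbb C)$ by Maga and Z\'abr\'adi \cite{MZ}, and for most quasi-split groups by Marshall \cite{Ma}. Non-trivial $K$-types are treated by Ramacher and Wakatsuki \cite{RW}, whose paper was the starting point of the present one, and by Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM}. These results rest on amplification, and in higher rank the savings are small. For $\mathrm{PGL}(n,\mathbb R)$, the saving made explicit in \cite{Gi} has order $n^{-6}$, out of an exponent $n(n-1)/8$ of $\lambda$.

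The question behind this work, raised in \cite{Sar}, is to find the true exponent. It need not be zero. Rudnick and Sarnak \cite{RS} found forms of size $\lambda^{1/4}=N^{1/4}$ on arithmetic hyperbolic $3$-manifolds, where amplification gives the upper bound $\lambda^{5/12+\varepsilon}$ \cite{BHM}. Lapid and Offen \cite{LO} showed that base change forms on $\SL(n,\mathbb C)/\mathrm{SU}(n)$ reach $N^{1/4}$ for every $n$, up to a ratio of $L$-values at $1$. Whether larger values occur is unknown. Our aim is to answer this question over function fields with a large field of constants.

\medskip

Let $n\ge2$, let $k=\mathbb F_q$ have characteristic $p>n$, and put $F=k(T)$, $t=1/T$, $\cO=k[[t]]$. Let $D$ be either $M_n(F)$ or a central division algebra of degree $n$ over $F$ which splits at $\infty$. We identify $D_\infty^\times$ with $G=\GL_n(k((t)))$. For a compact open subgroup $K_f$ of $D^\times(\bA_{\rm fin})$, the space
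\[
\cX:=D^\times\backslash D^\times(\bA)/t^{\Z}K_f
\]
is a finite union of arithmetic quotients of $G/t^\Z$. It is compact if $D$ is a division algebra, and we give it the invariant probability measure. Put $G(c)=1+t^cM_n(\cO)$ for $c\geq1$. A function invariant under $G(c)$ has wavelength at least $q^{-c}$, so the spectral aspect is the limit $c\to\infty$. A principal series representation has up to about
\[
N_c:=q^{cn(n-1)/2}
\]
independent $G(c)$-fixed vectors, and the analogue of \eqref{eq:convex} is the bound $N_c^{1/2}$.

We call a discrete automorphic representation $\pi$ of $D^\times$ \emph{geometrically cuspidal} if its transfer to $\GL_n$ is cuspidal and is not isomorphic to its twist by a non-trivial character $\zeta^{\deg\det}$. A \emph{Hecke--Maass form of depth at most $c$} is a $G(c)$-invariant function $\phi$ on $\cX$ with $\norm\phi_2=1$ that lies in such a $\pi$. If $D_w$ is a division algebra and $K_f$ is maximal at some place $w$, this excludes only the one-dimensional representations, see Lemma \ref{lem:st}. We consider three types of forms.
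\begin{itemize}
\item[(U)] $\phi$ is invariant under $K=\{g\in\GL_n(\cO): g^*g=1\}$, where $g^*(t)={}^{\mathsf t}g(-t)$.
\item[(O)] $\phi$ is invariant under the group $K$ defined in the same way with $g^*={}^{\mathsf t}g$.
\item[(M)] $\phi$ is an eigenvector of $G(\lceil c/2\rceil)$.
\end{itemize}
Type (U) is the analogue of a Maass form on $\SL(n,\mathbb C)/\mathrm{SU}(n)$, with $t\mapsto-t$ in place of complex conjugation. Type (O) corresponds to $\SL(n,\mathbb R)/\mathrm{SO}(n)$. Type (M) consists of the microlocalized vectors, which play the role of holomorphic forms of large weight.

Our first main result, Theorem \ref{thm:upper}, states that there is a constant $C$, depending only on $n$, such that on every compact set $\Omega\subset\cX$
\begin{equation}\label{eq:main}
\norm{\phi|_\Omega}_\infty\ll C^c N_c^{1/4}\qquad\text{for $\phi$ of type (U) or (M)},
\end{equation}
while for type (O) the exponent $1/4$ is replaced by $\lfloor n^2/4\rfloor/(n^2-n)$. The latter is at most $1/3$ for $n\geq3$ and tends to $1/4$. Note that $C^c\le N_c^\varepsilon$ for all $c$ as soon as $q\ge q_0(n,\varepsilon)$. Over number fields, the exponent $1/4$ for type (M) is known for holomorphic forms on $\GL_2$ \cite{KS}, while on $\GL_n$ a small power saving is proved in \cite{Hu}.

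Our second main result, Theorem \ref{thm:lower}, shows that \eqref{eq:main} is sharp. For every $n$ there are compact quotients $\cX$ on which, for all large $c$,
\begin{equation}\label{eq:sharp}
N_c^{1/4}\ll\max_\phi\norm\phi_\infty\ll N_c^{1/4+\varepsilon},\qquad q\geq q_0(n,\varepsilon),
\end{equation}
the maximum being taken over the forms of type (U) and depth at most $c$. Here $q$ is fixed and $c\to\infty$.

\medskip

We now describe the method. Sawin \cite{Saw} observed that the values of a Hecke eigensheaf at a bundle are governed by the dimension of the variety of nilpotent Higgs fields on that bundle, and carried out a version of this idea for newforms of squarefree level on $\GL_2$. Our forms are wildly ramified and may live on a division algebra, so we neither construct eigensheaves nor use Whittaker expansions. We start instead from an amplifier so long that it isolates $\pi$. Its kernel is an exponential sum, and so it also makes sense over every extension $k_m=\mathbb F_{q^m}$. Spectral theory over $k_m$, with $m\to\infty$, shows that the simple perverse sheaves which contribute significantly to this kernel have nilpotent singular support. This bounds the weights of the sum. A separate argument bounds its Betti numbers by $C^c$, and the two bounds together give an estimate for $m=1$.

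The nilpotence of singular supports was conjectured by Laumon \cite{Lau}. The last step in our proof of it is the argument of Nadler and Yun \cite{NY}, adapted to positive characteristic in \cite{AGKRRV}. The Betti number bound combines Sawin's formula for characteristic cycles of symmetric powers with methods of Katz \cite{K1}; compare also \cite{SFFK}. The lower bound follows the period argument of \cite{RS}, see also \cite{BrM}.

The results have three limitations. They do not imply anything over number fields. For fixed $q$ the factor $C^c$ is a real loss, and for small $q$ the bound \eqref{eq:main} is empty. Finally, we do not claim that the exponents for types (O) and (M) are sharp.

Section \ref{sec:hecke} sets up Hecke operators on moduli spaces, and Section \ref{sec:sheaves} contains the estimates for trace functions. In Section \ref{sec:spectral} we construct the amplifier and prove nilpotence. Section \ref{sec:nilp} bounds the dimension of the relevant varieties of Higgs fields. The main results are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

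Throughout, $C$ denotes constants that depend only on $n$. Constants implied by $\ll$ and $O$ may depend on $q$, $D$, $K_f$ and $\Omega$. Those implied by $\ll^*$ and $O^*$ may depend on everything except $m$.

\section{Hecke operators on moduli of framed modules}\label{sec:hecke}

\subsection{Galois representations}
Fix a prime $\ell\ne p$, an isomorphism $\Ql\simeq\mathbb C$, and a non-trivial additive character $\psi$ of $k$. Let $X=\bP^1_k$, and let $\cD$ be a maximal $\cO_X$-order in $D$ with $\cD_\infty=M_n(\cO)$. We use the following results, over $F$ and over its constant extensions $F_m=k_m(T)$.
\begin{itemize}
\item Automorphic representations of a division algebra transfer to discrete representations of $\GL_n$, compatibly with the local correspondence. They satisfy multiplicity one and strong multiplicity one \cite{BR}.
\item The $L^2$-spectrum of $\GL_n$ is induced from discrete representations of Levi subgroups. A discrete representation with a generic local component is cuspidal \cite{MW}.
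\item Unitary cuspidal representations of $\GL_n$ correspond to irreducible lisse Weil sheaves of rank $n$, pure of weight $0$, compatibly with the local correspondence \cite{Laf}. The local correspondence preserves depth, also for inner forms \cite[Theorem 2.9]{ABPS}.
\end{itemize}
An irreducible sheaf which is geometrically reducible is induced from a constant extension. Hence $\pi$ is geometrically cuspidal exactly when it corresponds to a geometrically irreducible sheaf $\sigma$.

\begin{lem}\label{lem:st}
Suppose that $D_w$ is a division algebra and $K_f\supset\cD_w^\times$ for some place $w$. Then every $\pi$ that contributes to $L^2(\cX)$ is one-dimensional or geometrically cuspidal.
\end{lem}
\begin{proof}
The component $\pi_w$ is an unramified character. At $w$, the transfer of $\pi$ is therefore a character or an unramified twist of the Steinberg representation. In the first case $\pi$ is one-dimensional. In the second the transfer is cuspidal, and the monodromy of $\sigma$ at $w$ is a single Jordan block. As $\sigma$ is geometrically semisimple, it is geometrically irreducible.
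\end{proof}

\subsection{An auxiliary place}
Choose a polynomial $\mathfrak n$, divisible by the ramified places of $D$, such that $K_f$ contains the principal congruence subgroup of level $\mathfrak n$. Fix a further finite place $v$. Let $S$ consist of $\infty$, $v$ and the places dividing $\mathfrak n$, and put $U=X\setminus S$. Let $I\subset\GL_n(\cO_v)$ be the group of matrices that are upper unipotent modulo $v$, and let $\theta_v(g)=\psi(\mathrm{Tr}_{k(v)/k}\sum_ig_{i,i+1})$. We use $\theta_v$ to remove the non-tempered spectrum.

\begin{lem}\label{lem:aux}
\begin{enumerate}
\item A smooth representation of $\GL_n(F_v)$ with a non-zero $(I,\theta_v)$-eigenvector has a non-zero Whittaker functional.
\item Every unramified tempered representation $\pi_v$ has a unit $(I,\theta_v)$-eigenvector $u$ such that the unit spherical vector equals $\sum_g a_g\pi_v(g)u$, where $g$ runs over a fixed finite set and $\sum|a_g|\ll1$.
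\end{enumerate}
\end{lem}
\begin{proof}
(1) We prove the same statement for the mirabolic subgroup $P_n$ and the group $I\cap P_n$, by induction on $n$. A smooth representation of $P_n$ is the space of compactly supported sections of an equivariant sheaf on the dual $F_v^{n-1}$ of its unipotent radical \cite[\S5]{BZ}. In suitable coordinates an eigenvector is supported on $(\fp_v,\dots,\fp_v,1+\fp_v)$. The group $I\cap\GL_{n-1}$ acts transitively on this set, so the germ of the eigenvector at $(0,\dots,0,1)$ is non-zero. The stalk there is a twisted Jacquet module, on which $P_{n-1}$ acts, and the germ is an eigenvector for $I\cap P_{n-1}$.

(2) Realize the unitary unramified principal series, which are irreducible, on a fixed space of functions on $\GL_n(\cO_v)$. Let $u$ be the eigenvector supported on the big Bruhat cell modulo $v$. For each value of the parameter, some translate of $u$ has non-zero spherical component. This component is continuous in the parameter, which ranges over a compact torus. Hence finitely many translates suffice to keep one of the components away from zero. The spherical component is the average over $\GL_n(\cO_v)$, and the claim follows.
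\end{proof}

\subsection{Framed modules}
Fix $c$, one of the three types, and a form $\phi\in\pi$ with sheaf $\sigma$ on $U$. Let $\fN\geq c\infty+v+\operatorname{div}\mathfrak n$ be a divisor supported on $S$. Let $Z$ be the stack of locally free right $\cD$-modules $\cE$ of rank one with a framing $\tau:\cD|_\fN\simeq\cE|_\fN$, taken modulo twists by $\cO_X(\infty)$. It is smooth of pure dimension \cite[\S4]{LRS}. The groupoid $Z(k_m)$ is the adelic quotient of $D_m^\times$, where $D_m=D\otimes k_m$, by $t^\Z$ and the principal congruence subgroup of level $\fN$. The algebraic group $H=(\cD|_\fN)^\times$ acts on $Z$ by changing the framing. For $V=Z$, and for any variety $V$ over $k$, we put
\[
\langle f,f'\rangle=q^{-m\dim V}\sum_{z\in V(k_m)}\frac{f(z)\overline{f'(z)}}{|\operatorname{Aut}z|},\qquad \norm f^2=\langle f,f\rangle .
\]
The volume of $Z(k)$ is $O(1)$, independently of $\fN$, since $|H(k)|\le q^{\dim H}$.

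Let $J\subset H$ be the subgroup of those $h$ that are congruent to $1$ modulo $\mathfrak n$, are upper unipotent modulo $v$, and at $\infty$ satisfy
\[
h^*h\equiv1\bmod t^c\quad\text{for types (U), (O)},\qquad h\equiv1\bmod t^{\lceil c/2\rceil}\quad\text{for type (M)}.
\]
It is a smooth extension of $\mathrm O(n)$, or of the trivial group, by a connected unipotent group. Hence
\[
\epsilon_m:=|J(k_m)|\,q^{-m\dim J}\asymp1 .
\]
Let $\theta$ be the character $\theta_v$ of $J(k)$, multiplied for type (M) by the eigencharacter of $\phi$. Then $\theta=\psi\circ l$, where the homomorphism $l:J\to\mathbb G_a$ is the restriction of an affine linear function. We extend $\theta$ to $J(k_m)$ by means of the trace.

Let $\cH_m\subset L^2(Z(k_m))$ be the space of functions that transform by $\theta$ under the factor of $J(k_m)$ at $v$. Let $\cH_m^J\subset\cH_m$ be the space of those that transform by $\theta$ under all of $J(k_m)$. By Lemma \ref{lem:aux}(2), there are a function $\phi'\in\pi\cap\cH_1^J$ and a fixed compact set $\Omega'\subset D^\times(\bA)$ with
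\begin{equation}\label{eq:phi'}
\norm{\phi'}\ll1,\qquad\norm{\phi|_\Omega}_\infty\ll\sup_{y\in\Omega'}|\phi'(y)|.
\end{equation}

\subsection{Hecke operators}
For a monic $\fa\in k_m[T]$ prime to $S$, put
\[
(\T_\fa f)(\cE)=q^{-m(n-1)\deg\fa/2}\sum_{\cE'}f(\cE'),
\]
where $\cE'\subset\cE$ runs over the submodules of reduced norm $\fa$, with the induced framing. Near a point $x\in U$, Morita equivalence identifies our modules with vector bundles of rank $n$. For $1\le r\le n$ and $x\in U(k_m)$, let $\T^r_x$ be $q^{-mr(n-r)/2}$ times the sum over those $\cE(-x)\subset\cE'\subset\cE$ for which $\cE/\cE'$ has dimension $r$ under this identification. We normalize the Langlands correspondence so that, on the representation attached to a sheaf $\sigma'$, the operator $\T_x^r$ has eigenvalue $\tr(\Fr_x,\Lambda^r\sigma')$ and $\T_\fa$ has eigenvalue
\[
\lambda_{\sigma'}(\fa)=\prod_{w^a\|\fa}\tr(\Fr_w,\mathrm{Sym}^a\sigma').
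\]

\begin{lem}\label{lem:spec}
Suppose that $D_m$ is split or a division algebra. Then every point in the joint spectrum of the Hecke operators on $\cH_m$ is given by a lisse Weil sheaf $\sigma'$ of rank $n$ on $U\otimes k_m$, pure of weight $0$. The dimension of $H^1_c(U_{\bar k},\sigma^\vee\otimes\sigma')$ is $O^*(1)$, and on $\cH^J_m$ it is at most $Cc+O(1)$. The group $H^2_c(U_{\bar k},\sigma^\vee\otimes\sigma')$ vanishes unless $\sigma'\simeq\sigma\otimes\zeta^{\deg}$ with $\zeta^n=1$, in which case it is a line with eigenvalue $\zeta q^m$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:aux}(1), all representations that occur are generic at the places above $v$. They, or their transfers to $\GL_n$, are therefore induced from unitary cuspidal representations, and this gives $\sigma'$. The slopes of $\sigma'$ are bounded by the level, so the Grothendieck--Ogg--Shafarevich formula bounds $H_c^1$. Since $\sigma$ is geometrically irreducible of rank $n$, a non-zero $H^2_c$ forces $\sigma'\simeq\sigma\otimes\zeta^{\deg}$. Both central characters are trivial on $t$, whence $\zeta^n=1$.
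\end{proof}

In particular $\norm{\T^r_x}\le2^n$ on $\cH_m$. We write $\Pi_\zeta$ for the orthogonal projection onto the eigenspace of $\sigma\otimes\zeta^{\deg}$, and put $\Pi=\sum_\zeta\Pi_\zeta$. The lemma applies whenever $m$ is prime to $n$, and also whenever $m$ is sufficiently divisible.

\subsection{Hecke correspondences and covectors}\label{sec:corr}
Fix $y\in\Omega'$ and regard it as a point of $Z(k)$. Choose $H$-stable open substacks of finite type $y\in Z_0\subset Z_1\subset Z_2\subset Z_3$, such that all modifications of points of $Z_i$ of the kind used in $\T^r_x$, in either direction, lie in $Z_{i+1}$. Enlarging $\fN$, we may assume that $Z_3$ is a quasi-projective scheme. Indeed, this holds for bounded families of framed vector bundles, and forgetting the action of $\cD$ is an affine morphism. None of our final bounds will depend on $\fN$.

Let $\mathrm{Hk}^r$ be the space of triples $(x,\cE'\subset\cE)$ that define $\T^r_x$, with its projections $\mathrm p=(\cE,x)$ and $\mathrm p'=\cE'$. Both $\mathrm p$ and $(\mathrm p',x)$ are Grassmannian bundles. For a complex $A$ on $Z_{i+1}$, put
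\[
\bT^rA=\mathrm p_*\mathrm p'^*A\,[r(n-r)+1]\big(r(n-r)/2\big)\qquad\text{on }Z_i\times U .
\]
Its trace function is obtained from that of $A$ by applying $\pm\T^r_x$.

The cotangent space of $Z$ at $\cE$ is $H^0(X,\mathcal End(\cE)^\vee\otimes\omega_X(\fN))$. By means of the reduced trace we regard a covector $\xi$ as a Higgs field, that is, as a rational endomorphism of $\cE$ with values in $\omega_X$. Its pairing with the tangent vector generated by $Y\in\Lie H$ is $\pm\sum_{s\in S}\operatorname{Res}_s\tr(Y\tau^{-1}\xi\tau)$. At a point of $\mathrm{Hk}^r$ one has
\begin{equation}\label{eq:cot}
\mathrm p'^*\xi'=\mathrm p^*(\xi,\eta)\iff \xi'=\xi\text{ generically, and }\eta=\pm\tr\big(\xi(x)\,|\,\cE/\cE'\big).
\end{equation}
To see this, first keep $x$ fixed. The deformations of $\cE'\subset\cE$ are then given by $H^1$ of $(\mathcal End\,\cE\cap\mathcal End\,\cE')(-\fN)$, and Serre duality gives the first condition. Next, keep $\cE'$ fixed and move $x$. Locally $\cE=\gamma\cE'$, where $\gamma$ is diagonal with $r$ entries $(T-x)^{-1}$ and $n-r$ entries $1$. The pairing of $\xi$ with this deformation is $\pm\operatorname{Res}_x\tr(\xi\,\partial_x\gamma\,\gamma^{-1})$, which gives the second condition.

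\section{Singular supports and bounds for trace functions}\label{sec:sheaves}

\subsection{Orthogonality}
Let $V$ be a smooth variety of pure dimension over $k$. We write $t_m(P)$ for the trace function of a complex $P$ on $V(k_m)$. The \emph{constituents} of $P$ are the simple subquotients of its perverse cohomology sheaves over $\bar k$. We call a perverse sheaf \emph{normalized} if it is pure of weight $\dim V$. The theory of weights \cite{BBD} will be used freely.

\begin{lem}\label{lem:orth}
\begin{enumerate}
\item If $B$ and $B'$ are normalized and $B'$ is geometrically simple, then
\[
\langle t_mB,t_mB'\rangle=\tr\big(\Fr^m,\Hom_{\bar k}(B',B)\big)+O^*(q^{-m/2}).
\]
This tends to zero only if $B'$ is not a constituent of $B$.
\item Let $P$ be an integral linear combination of mixed complexes. There is an $m_0$ such that $t_mP=\sum_B\mu_B(m)\,t_mB$ for all $m\equiv1\bmod m_0$. Here $B$ runs over normalized, geometrically simple and geometrically distinct constituents of these complexes. For large such $m$ one has $\mu_B(m)\ll^*\norm{t_mP}$.
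\item Let $E$ be normalized and geometrically simple on $V\times U$, and let $\cL$ be lisse and pure of weight $0$ on $U$. Suppose that $E$ is not geometrically of the form $B\boxtimes\cL'[1]$ with $\cL'$ a summand of $\cL$. Then the function $q^{-m}\sum_{x\in U(k_m)}t_mE(\cdot,x)\,\overline{t_m\cL(x)}$ has norm $O^*(q^{-m/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is the orthogonality theorem \cite[\S1.7]{K2}, combined with the geometric semisimplicity of $B$. The eigenvalues on $\Hom_{\bar k}(B',B)$ have modulus one, which gives the last statement.

(2) A simple perverse sheaf over $k$ is either geometrically simple, or induced from some $k_s$ with $s>1$. In the second case its trace function vanishes unless $s\mid m$. Let $m_0$ be divisible by all $s$ that occur. The bound follows from (1), since the Gram matrix of the $t_mB$ tends to the identity.

(3) The function is the trace function of $\mathrm{pr}_!(E\otimes\cL^\vee)(1)$. Its $i$-th perverse cohomology has weights at most $\dim V+i-1$, and vanishes for $i>1$. For $i=1$ it can be non-zero only if $E\otimes\cL^\vee$ has a non-zero quotient pulled back from $V$ \cite[4.2.6]{BBD}, and the hypothesis excludes this.
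\end{proof}

\subsection{Singular supports}
In the rest of this section we work over $\bar k$. A complex $P$ on $V$ has a singular support $\Ss(P)\subset T^*V$ and a characteristic cycle $\CC(P)$ \cite{Be,S1}; for $\Ql$-coefficients see \cite{Ba,UYZ}. We need the following facts.
\begin{itemize}
\item[(S1)] $\Ss(P)$ is closed, conical and of pure dimension $\dim V$. It is the union of the singular supports of the constituents of $P$, and it commutes with smooth pull-back. The vanishing cycles of $P$ along a function $g$ are supported on the set where $dg\in\Ss(P)$.
\item[(S2)] If $P$ is perverse, these vanishing cycles are non-zero at every isolated point of that set \cite[Theorem 5.9, Proposition 5.14]{S1}.
\item[(S3)] Let $i:W\to V$ be a smooth subvariety of codimension $s$ whose conormal bundle meets $\Ss(P)$ only in the zero section. Then $i^!P\simeq i^*P[-2s]$ \cite[Proposition 8.13]{S1}. If $P$ is perverse, it follows from \cite[4.1.10]{BBD} that $i^*P[-s]$ is perverse.
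\item[(S4)] If $V$ is projective and $W$ is a general linear section, then $\chi(W,P)$ depends only on $\CC(P)$ and $\dim W$ \cite[Theorems 7.6, 7.13]{S1}. Characteristic cycles are compatible with external products \cite{S2}.
\item[(S5)] Let $M$ be perverse on $\bP^1$. Let $M^{\langle s\rangle}$ be the alternating part of the direct image of $M^{\boxtimes s}$ on $\mathrm{Sym}^s\bP^1=\bP^s$. Then $\CC(M^{\langle s\rangle})$ depends only on $\CC(M)$ and $s$ \cite[\S2]{Saw}.
\end{itemize}

The next lemma is the observation of \cite{Saw} mentioned in the introduction.

\begin{lem}\label{lem:stalk}
If $B$ is normalized and the fibre of $\Ss(B)$ at $y\in V(k)$ has dimension at most $\nu$, then $t_mB(y)\ll^*q^{m\nu/2}$.
\end{lem}
\begin{proof}
We may assume $\nu\le\dim V$. Choose a smooth subvariety $W\ni y$ of dimension $\nu$ whose conormal space at $y$ meets the fibre only in $0$. Then (S3) applies near $y$, so the stalk $B_y$ lies in degrees at most $\nu-\dim V$. Its weights are therefore at most $\nu$.
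\end{proof}

\subsection{Betti numbers}
Let $\cF$ be a lisse sheaf on a dense open subset of the affine line, extended by zero to $\bP^1$. Let $a(\cF)$ be the sum of $\rk\cF+\mathrm{Swan}_x\cF$ over the missing points $x$. The symmetric power $\cF^{(s)}$, given by $\cF^{(s)}[s]=(\cF[1])^{\langle s\rangle}$, is a sheaf on the space $\mathbf A^s$ of monic polynomials of degree $s$. For $\cF=\sigma$ its trace function is $\lambda_\sigma$. We write $b(\cdot)$ for the sum of the Betti numbers of a complex.

\begin{proposition}\label{prop:betti}
Let $\cF_1,\cF_2,\cF_3$ be such sheaves, of rank at most $n$. Let $W\subset\mathbf A^{s_1}\times\mathbf A^{s_2}\times\mathbf A^{s_3}$ be defined by $u$ equations of degree at most $n+1$. Put $s=\sum s_i$ and $a=\sum a(\cF_i)$. Then
\[
b\big(R\Gamma_c(W,\cF_1^{(s_1)}\boxtimes\cF_2^{(s_2)}\boxtimes\cF_3^{(s_3)})\big)\le C^{s+u+a}.
\]
\end{proposition}
\begin{proof}
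Let $Y=\prod\bP^{s_i}$ and $P=\boxtimes_i(\cF_i[1])^{\langle s_i\rangle}$. This perverse sheaf vanishes outside the affine part of $Y$. For a closed subset $Y'$, write $b(Y')$ for $b(R\Gamma(Y',P))$. The equations of $W$ extend to sections $f_1,\dots,f_u$ of $\cO(n+1,n+1,n+1)$. Let $\beta(i,j)$ be the value of $b$ on the common zero set of $f_1,\dots,f_i$ and of $j$ general sections. It vanishes for $j>s$, and we have to bound $\beta(u,0)$.

We first reduce to $i=0$. If $R$ is a complex on $\bP^1$ with generic stalk $R_\eta$, then at every point $x$
\begin{equation}\label{eq:P1}
b(R_x)\le b(R\Gamma(\bP^1,R))+2b(R_\eta).
\end{equation}
Indeed, each cohomology sheaf $\mathcal G$ of $R$ satisfies $\dim\mathcal G_x\le h^0(\mathcal G)+\rk\mathcal G$ and $h^2(\mathcal G)\le\rk\mathcal G$, and the only differentials in the hypercohomology spectral sequence go from $H^0$ to $H^2$.

Apply \eqref{eq:P1} to the direct image of $P$ from the total space of the pencil spanned on $Y'$ by two sections $f$ and $g$. The cohomology of this total space is an extension of that of $Y'$ and a shift of that of the base locus. Hence, for a general member $g'$ of the pencil,
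\[
b(Y'\cap\{f=0\})\le b(Y')+b(Y'\cap\{f=g=0\})+2\,b(Y'\cap\{g'=0\}).
\]
Taking $f=f_{i+1}$ and $g$ general, we get $\beta(i+1,j)\le\beta(i,j)+\beta(i+1,j+1)+2\beta(i,j+1)$. Therefore $\beta(i+1,j)\le3\sum_{j'\ge j}\beta(i,j')$, and
\[
\beta(u,0)\le\sum_j2^j\beta(u,j)\le 6^u\sum_{j\le s}2^j\beta(0,j).
\]

Let $Y_j$ be the zero set of $j$ general sections. By (S3), Artin's vanishing theorem and duality, the cohomology of $P$ on $Y_j$ outside the middle degree is part of its cohomology on $Y$. Thus $\beta(0,j)\le|\chi(Y_j,P)|+2b(Y)$. The complex $R\Gamma(Y,P)$ is a tensor product of graded exterior powers of the $R\Gamma(\bP^1,\cF_i[1])$, so $b(Y)\le C^{s+a}$.

By (S4) and (S5), the number $\chi(Y_j,P)$ does not change if each $\cF_i[1]$ is replaced by a perverse sheaf with the same characteristic cycle. We choose the direct sum of $\Ql[1]^{\rk\cF_i}$ and of skyscraper sheaves of total dimension $a(\cF_i)$. Then $P$ becomes a sum of at most $C^{s+a}$ direct images of shifted constant sheaves. Each comes from a product of at most $3n$ projective spaces, mapped to $Y$ by multiplication of polynomials. Such a product is a union of at most $2^s$ affine cells. In each cell, the inverse image of $Y_j$ is defined by $j$ equations of degree at most $\delta=3n(n+1)$. By \cite[Theorem 12]{K1}, the sum of its compactly supported Betti numbers is at most $3(2+\delta)^{s+j}$. Hence $|\chi(Y_j,P)|\le C^{s+a}$.
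\end{proof}

\section{Spectral asymptotics for Hecke operators}\label{sec:spectral}

\subsection{A long amplifier}
On $\cH^J_m$ consider the operator
\[
\Theta_j=q^{-mj}\sum_{\deg\fa=j}\overline{\lambda_\sigma(\fa)}\,\T_\fa .
\]

\begin{proposition}\label{prop:amp}
If $m$ is prime to $n$, then in operator norm
\[
\Theta_j=\kappa_m\sum_\zeta\zeta^j\,\Pi_\zeta+O\big(C^cq^{-mj/3}\big),\qquad\text{where}\quad C^{-c}\ll|\kappa_m|\ll C^c .
\]
\end{proposition}
\begin{proof}
Put $Q=q^m$. By the spectral theorem it suffices to compute the eigenvalue of $\Theta_j$ at each $\sigma'$ from Lemma \ref{lem:spec}. It is $Q^{-j}$ times the coefficient of $u^j$ in
\[
\sum_\fa\overline{\lambda_\sigma(\fa)}\lambda_{\sigma'}(\fa)u^{\deg\fa}
=\frac{\det(1-u\Fr^m,H_c^1(\sigma^\vee\otimes\sigma'))}{\det(1-u\Fr^m,H_c^2(\sigma^\vee\otimes\sigma'))}\prod_{w}E_w(u^{\deg w}).
\]
Here $E_w(z)=1+O_n(z^2)$ is a polynomial whose degree and coefficients are bounded in terms of $n$. On the disc $|u|\le Q^{-2/3}$ the product is holomorphic and $O_n(1)$, and the numerator is $O(C^c)$ by Deligne's theorem. The denominator is $1-\zeta Qu$ if $\sigma'=\sigma\otimes\zeta^{\deg}$, and $1$ otherwise. Integrating over the boundary of the disc gives the formula, with
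\[
\kappa_m=\det\big(1-Q^{-1}\Fr^m,H^1_c(\sigma^\vee\otimes\sigma)\big)\prod_wE_w(Q^{-\deg w}),
\]
the product being formed with $\sigma'=\sigma$. The determinant has at most $Cc+O(1)$ factors, each within $Q^{-1/2}$ of $1$. For $z=Q^{-\deg w}$, the local factor of the series on the left is at least $1$, so $E_w(z)\ge(1-z)^{n^2}$. Together with $E_w(z)=1+O_n(z^2)$, this bounds the product from below.
\end{proof}

\subsection{Nilpotence of singular supports}
We call a perverse sheaf on $Z_i$ or $Z_i\times U$ \emph{equivariant} if it transforms under the identity component $J^\circ$ by the Artin--Schreier sheaf of $\theta$. Since $J^\circ$ is connected, this property passes to subquotients \cite[4.2.6]{BBD}. It is preserved by the $\bT^r$. The trace function of an equivariant sheaf on $Z_i$, extended by zero, lies in $\cH_m$. By (S1), the singular support of an equivariant sheaf annihilates the tangent vectors generated by $\Lie J$.

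\begin{proposition}\label{prop:nilp}
Let $A$ be an equivariant constituent of a mixed complex on $Z_3$. Let $B$ be a simple perverse sheaf on $Z_2\otimes\bar k$ such that $B\boxtimes\sigma[1]$ is a constituent of $\bT^1A$. Then every covector of $\Ss(B)$ over $Z_0$ is a nilpotent Higgs field.
\end{proposition}
\begin{proof}
The statement is geometric. We may therefore let $m$ run over the multiples of a sufficiently divisible integer, so that $D_m$ is split and the finitely many simple sheaves below have normalized models. All error terms in this proof refer to the norm $\norm\cdot$.

\emph{Step 1. If $A'$ is normalized and equivariant on $Z_{i+1}$, then $\bT^rA'$ is a normalized perverse sheaf.} The complex $\bT^rA'$ is pure of weight $\dim Z+1$. Its trace functions have bounded norm, because $\norm{\T^r_x}\le2^n$ on $\cH_m$. If its highest non-zero perverse cohomology were in degree $s>0$, then by Lemma \ref{lem:orth}(1) these norms would be $\gg^* q^{ms/2}$ for infinitely many $m$. So there is no perverse cohomology in positive degrees. By the relative hard Lefschetz theorem there is none in negative degrees.

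\emph{Step 2. Construction of an approximate eigenfunction.} By Step 1, $\bT^1A$ is geometrically semisimple. Write the sum of all its simple summands of the form $(\cdot)\boxtimes\sigma[1]$ as $B'\boxtimes\sigma[1]$. Then $B'$ is normalized and equivariant on $Z_2$, and has $B$ as a summand. Put
\[
f_m=q^{-m}\sum_{x\in U(k_m)}\overline{\lambda_\sigma(x)}\;\T^1_x\,t_mA .
\]
By Lemma \ref{lem:orth}(3), we have $f_m=\pm t_mB'+O^*(q^{-m/2})$ on $Z_2$. On the other hand, by Lemma \ref{lem:spec} and Deligne's theorem, the sum $q^{-m}\sum_x\overline{\lambda_\sigma(x)}\lambda_{\sigma'}(x)$ equals $\zeta+O^*(q^{-m/2})$ for $\sigma'=\sigma\otimes\zeta^{\deg}$, and is $O^*(q^{-m/2})$ on the rest of the spectrum. Hence
\[
t_mB'=\pm\sum_\zeta\zeta\,\Pi_\zeta\, t_mA+O^*(q^{-m/2})\qquad\text{on }Z_2 .
\]

\emph{Step 3. The singular support of $\bT^rB$ on $Z_1\times U$ lies in $T^*Z_1\times0$.} Apply $\T_x^r$ to the last formula. On $Z_1\times U$ we obtain
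\[
t_m(\bT^rB')(z,x)=f'_m(z)\,\tr(\Fr_x,\Lambda^r\sigma)+O^*(q^{-m/2}),\qquad\norm{f'_m}\ll^*1 .
\]
Let $E$ be a constituent of $\bT^rB'$ that is not of the form $(\cdot)\boxtimes\cL'[1]$ with $\cL'$ lisse. By Lemma \ref{lem:orth}(3), $\langle t_m\bT^rB',t_mE\rangle$ tends to zero. This contradicts Step 1 and Lemma \ref{lem:orth}(1). So there is no such $E$, and the claim follows.

\emph{Step 4.} Suppose that $\xi_0\in\Ss(B)$, lying over $\cE_0'\in Z_0$, is not nilpotent. Choose $x_0\in U$ at which $\xi_0$ has an eigenvalue $\alpha\ne0$, and let $r$ be its multiplicity. Let $\cE_0\supset\cE_0'$ be the modification at $x_0$ along the generalized eigenspace of $\alpha$, and let $h_0\in\mathrm{Hk}^r$ be the resulting point. By \eqref{eq:cot}, $\mathrm p'^*\xi_0=\mathrm p^*(\xi_0,\eta_0)$ at $h_0$, where $\eta_0=\pm r\alpha$. As $p>n$, we have $\eta_0\neq0$.

Let $\Gamma$ be the variety of triples $(h,\xi,\eta)$ with $h\in\mathrm{Hk}^r$ and $\mathrm p^*(\xi,\eta)\in\Ss(\mathrm p'^*B)$. Let $\Gamma^\circ$ be the open neighbourhood of $(h_0,\xi_0,\eta_0)$ on which $\xi(x)$ has no common eigenvalue on $\cE/\cE'$ and $\cE'/\cE(-x)$. On $\Gamma^\circ$, each of the modules $\cE$, $\cE'$ is obtained from the other by modifying along a sum of generalized eigenspaces. Hence $\Gamma^\circ$ is quasi-finite both over $\Ss(B)\times U$ and over $T^*(Z_1\times U)$. In particular, the closure $\Sigma$ of its image in $T^*(Z_1\times U)$ has dimension at most $\dim(Z_1\times U)$.

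Choose a function $g$ near $z_0=\mathrm p(h_0)$ with $dg(z_0)=(\xi_0,\eta_0)$, and add to it a general quadratic form in local coordinates centred at $z_0$. Since $p\ne2$, the differentials of such forms span the cotangent space at every nearby point other than $z_0$. A dimension count then shows that $dg$ meets $\Sigma$ in finitely many points near $z_0$. Therefore $h_0$ is an isolated point of the set where $d(g\circ\mathrm p)\in\Ss(\mathrm p'^*B)$.

By (S2), the vanishing cycles of $\mathrm p'^*B$ along $g\circ\mathrm p$ have a non-zero direct summand supported at $h_0$. By proper base change, the vanishing cycles of $\bT^rB$ along $g$ are non-zero at $z_0$. Thus $(\xi_0,\eta_0)\in\Ss(\bT^rB)$, contrary to Step 3.
\end{proof}

\section{Nilpotent Higgs fields}\label{sec:nilp}

The first bound below is a form of the dimension estimate for twisted nilpotent cones in \cite{CL}. We give a proof that is compatible with involutions.

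\begin{lem}\label{lem:dim}
The variety of nilpotent matrices $\varphi\in M_n(\bar k[T])$ of degree at most $a$ has dimension at most $an(n-1)/2+C$. The subvariety on which $\varphi^*=\varphi$ has dimension at most $an(n-1)/4+C$ for type {\rm(U)}, and at most $a\lfloor n^2/4\rfloor+C$ for type {\rm(O)}.
\end{lem}
\begin{proof}
Regard $\varphi$ as a map $\cV\to\cV(a)$, where $\cV=\cO_X^n$. Its monodromy filtration at the generic point extends to a filtration of $\cV$ by subbundles $\cV_{\ge i}$ with $\varphi\cV_{\ge i}\subset\cV_{\ge i+2}(a)$. Let $\g_{\ge i}$ be the induced filtration of $\g=\mathcal End\,\cV$, with graded pieces $\g_i\simeq\g_{-i}^\vee$. Generically, $\operatorname{ad}\varphi:\g_i\to\g_{i+2}(a)$ is injective for $i\le-1$, as one checks on pairs of Jordan blocks. By duality it is surjective for $i\ge-1$.

It suffices to bound the tangent space, at this point, of the scheme of all pairs consisting of a filtration and a map of degree $2$ for it. That tangent space is $H^0(\cW)$, where
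\[
\cW=\{(Y,\delta)\in\g/\g_{\ge0}\oplus\g(a):\ \delta\equiv[Y,\varphi]\bmod\g_{\ge2}(a)\}.
\]
The bundle $\cW$ is an extension of $\g/\g_{\ge0}$ by $\g_{\ge2}(a)$. The map $\g\to\cW$, $Y\mapsto(Y,[Y,\varphi])$, is generically surjective, and $\g$ is a trivial bundle. Hence $H^1(\cW)=0$ and $h^0(\cW)=\deg\cW+\rk\cW$. Since $\g_{-1}\to\g_1(a)$ is generically bijective, $-\deg\g_1\le\frac a2\rk\g_1$. As $\deg\g_0=0$, we get
\[
\deg\cW=a\rk\g_{\ge2}-\deg\g_1\le a\rk\g_{\ge1}\le an(n-1)/2 .
\]
This proves the first bound.

The involution $*$ acts on the scheme of pairs, by passing to orthogonal complements. If $\varphi^*=\varphi$, our pair is a fixed point, and it suffices to bound the invariants in $H^0(\cW)$. For type (U), the action on $\cW$ covers $T\mapsto-T$. Then $\cW$ is a sum of equivariant line bundles, and for each of them the dimensions of the two eigenspaces in $H^0$ differ by at most one. This gives the second bound.

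For type (O) the action on $\cW$ is linear. Identify $\g$ with $\cV\otimes\cV=\fp\oplus\fh$, where $\fp=\mathrm{Sym}^2\cV$ and $\fh=\Lambda^2\cV$. The invariant part $\cW^+$ is an extension of $\fh/\fh_{\ge0}$ by $\fp_{\ge2}(a)$, and $\cW^-$ is an extension of $\fp/\fp_{\ge0}$ by $\fh_{\ge2}(a)$. The graded pieces of $\fp$ and $\fh$ differ only in the terms $\mathrm{Sym}^2\cV_i$ and $\Lambda^2\cV_i$. Therefore
\[
\deg\cW^+-\deg\cW^-=2\deg\cV_{\ge0}+2\deg\cV_{\ge1}+a\rk\cV_{\ge1}\le a\lfloor n/2\rfloor,
\]
because subbundles of $\cV$ have non-positive degree. Adding the bound for $\deg\cW$ gives $\deg\cW^+\le a\lfloor n^2/4\rfloor$.
\end{proof}

From now on put $\rho=n(n-1)/4$ for types (U) and (M), and $\rho=\lfloor n^2/4\rfloor$ for type (O).

\begin{proposition}\label{prop:dim}
For $y\in\Omega'$, the nilpotent covectors in $T^*_yZ\otimes\bar k$ that annihilate $\Lie J$ form a variety of dimension $\nu\le\rho c+O(1)$.
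\end{proposition}
\begin{proof}
By Tsen's theorem $D\otimes\bar k\simeq M_n(\bar k(T))$. Write a covector as $\varphi\,dt/t$. If it annihilates $\Lie J$, its poles at the finite places are bounded. So $h\varphi$ is a polynomial matrix for a fixed polynomial $h$, which we may take to be even.

At $\infty$, the matrix of $\varphi$ in the framing is $\Phi=g^{-1}\varphi g$, where $g\in\GL_n(\bar k((t)))$. Since $\Omega'$ is compact, $g$ lies in one of finitely many cosets of $\GL_n(\bar k[[t]])$. After conjugating by one of finitely many rational matrices and enlarging $h$, we may assume that $g\in\GL_n(\bar k[[t]])$. The residue pairing of Section \ref{sec:corr} now gives the following conditions. For type (M), $\Phi$ has a pole of order at most $\lceil c/2\rceil$, and Lemma \ref{lem:dim} applied to $h\varphi$ proves the claim. For types (U) and (O), $\Phi$ has a pole of order at most $c$, and $\Phi-\Phi^*$ is regular.

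In the latter cases put $b=\deg h$. Let $\Lambda(g)$ be the cone of nilpotent polynomial matrices $\varphi'$ of degree at most $c+b$ for which $g^{-1}\varphi'g-(g^{-1}\varphi'g)^*$ has a pole of order at most $b$. Then $h\varphi\in\Lambda(g)$. The substitution $t\mapsto st$ commutes with $*$, so $\Lambda(g(st))\simeq\Lambda(g)$ for $s\ne0$. These cones form a closed family over the $s$-line. By semicontinuity of the fibre dimension,
\[
\dim\Lambda(g)\le\dim\Lambda(g(0))=\dim\Lambda(1).
\]
On $\Lambda(1)$, the condition $\varphi'^*=\varphi'$ amounts to at most $n^2(b+1)$ linear equations. The claim follows from Lemma \ref{lem:dim}.
\end{proof}

\section{Upper bounds for Hecke--Maass forms}\label{sec:upper}

\begin{thm}\label{thm:upper}
For every $n\geq2$ there is a constant $C$ with the following property. Let $q$ be a power of a prime $p>n$. Let $D$ be $M_n(F)$, or a central division algebra of degree $n$ over $F=\mathbb F_q(T)$ that splits at $\infty$. Let $\Omega\subset\cX$ be compact. Then every Hecke--Maass form $\phi$ of depth at most $c$ satisfies
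\[
\norm{\phi|_\Omega}_\infty\ll_{q,D,K_f,\Omega}
\begin{cases}
C^c\,q^{cn(n-1)/8}&\text{if $\phi$ is of type {\rm(U)} or {\rm(M)}},\\
C^c\,q^{c\lfloor n^2/4\rfloor/2}&\text{if $\phi$ is of type {\rm(O)}}.
\end{cases}
\]
\end{thm}
\begin{proof}
Fix $y\in\Omega'$, with underlying module $\cE_y$, and let $\nu$ be as in Proposition \ref{prop:dim}. Evaluation at $y$ is represented in $\cH_m^J$ by the function
\[
\delta_y(z)=\frac{q^{m\dim Z}}{|J(k_m)|}\sum_{h\in J(k_m),\ yh=z}\theta(h).
\]
Put $R_m=\norm{\Pi\delta_y}^2=(\Pi\delta_y)(y)$. Since $|\phi'(y)|^2\le\norm{\phi'}^2R_1$, it suffices by \eqref{eq:phi'} and Proposition \ref{prop:dim} to prove that
\begin{equation}\label{eq:goal}
R_1\ll C^cq^\nu .
\end{equation}

\emph{The kernel.} Let $d=\dim Z-\dim J$ and $e=d+\dim\End(\cE_y)$. These numbers do not depend on $\fN$, and $e\le n^2c+O(1)$. The stabilizer of $y$ in $H$ is $\operatorname{Aut}\cE_y$. Hence $\norm{\delta_y}^2\ll q^{me}$, and the annihilator of $\Lie J$ in $T_y^*Z$ has dimension at most $e$. Let $j$ be the least multiple of $n$ greater than $3e$, and put
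\[
f_m=\epsilon_m\Theta_j\delta_y,\qquad f_m'=\epsilon_m\Theta_{j-1}\delta_y .
\]
For $m$ prime to $n$, Proposition \ref{prop:amp} gives
\begin{gather}
f_m(y)=\epsilon_m\kappa_mR_m+O(C^c),\qquad \norm{f_m}^2\ll^*R_m+1\ll^*|f_m(y)|+1,\label{eq:A}\\
\norm{\T^1_xf_m'-\lambda_\sigma(x)f_m}\ll^*q^{-me/2}\qquad\text{for all }x\in U(k_m).\label{eq:B}
\end{gather}
Unfolding the definitions, we find for every $m$
\begin{equation}\label{eq:sum}
f_m(z)=q^{m(d-j(n+1)/2)}\sum_\gamma\overline{\lambda_\sigma(\operatorname{Nrd}\gamma)}\;\overline{\theta(\bar\gamma)} .
\end{equation}
Here $\gamma$ runs over the maps from $\cE_y$ to a twist of $\cE_z$ whose reduced norm divisor has degree $j$, and whose matrix $\bar\gamma$ in the two framings lies in $J$. These maps form a scheme of finite type over $Z_3$. Thus $f_m$ is the trace function on $Z_3$ of a mixed complex $P$ with equivariant constituents. In the same way $f_m'=t_mP'$.

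\emph{The weights.} Apply Lemma \ref{lem:orth}(2) to $P$ on $Z_2$. Apply it also to the combination of $\bT^1P'$ and $P\boxtimes\sigma$ on $Z_2\times U$ whose trace function appears in \eqref{eq:B}. Let $m\to\infty$ in a progression $m\equiv1\bmod m_0$, with $n\mid m_0$, that serves for both. Then
\[
f_m(y)=\sum_B\mu_B(m)\,t_mB(y),\qquad\mu_B(m)\ll^*\norm{f_m}.
\]
Suppose first that $B\boxtimes\sigma[1]$ is a constituent of $\bT^1P'$. Then it is a constituent of $\bT^1A$ for some constituent $A$ of $P'$. By Proposition \ref{prop:nilp} and Lemma \ref{lem:stalk}, we have $t_mB(y)\ll^*q^{m\nu/2}$. For any other $B$, the coefficient of $B\boxtimes\sigma[1]$ in the second combination is $\pm\mu_B(m)$. So \eqref{eq:B} gives $\mu_B(m)\ll^*q^{-me/2}$, while equivariance and Lemma \ref{lem:stalk} give $t_mB(y)\ll^*q^{me/2}$. Altogether $f_m(y)\ll^*q^{m\nu/2}\norm{f_m}+1$. With \eqref{eq:A} we conclude that
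\begin{equation}\label{eq:wt}
f_m(y)\ll^*q^{m\nu},\qquad m\equiv1\bmod m_0 .
\end{equation}

\emph{The Betti numbers.} For $z=y$, the maps $\gamma$ in \eqref{eq:sum} lie in the vector space $H^0(X,\mathcal End(\cE_y)(\frac jn\infty))$, which has dimension $nj+O(1)$. The condition $\bar\gamma\in J$ consists of at most $Cc+O(1)$ equations of degree at most $2$. It implies that $\operatorname{Nrd}\gamma$ is a polynomial of degree exactly $j$, prime to $S$. Introduce as further variables the monic polynomial $\fa$ proportional to $\operatorname{Nrd}\gamma$ and the scalar $l(\bar\gamma)$. They are tied to $\gamma$ by $j+1$ equations of degree at most $n+1$. Now apply Proposition \ref{prop:betti} to the constant sheaf, the sheaf $\sigma^\vee$ and an Artin--Schreier sheaf. Since $j$ and $a(\sigma)$ are at most $Cc+O(1)$, the Grothendieck trace formula gives
\[
f_m(y)=\sum_{i=1}^{M}\pm\alpha_i^m\quad\text{for all }m\geq1,\qquad M\ll C^c .
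\]
Group the terms according to the value of $\alpha_i^{m_0}$. By \eqref{eq:wt}, each group with $|\alpha_i|>q^\nu$ sums to zero for all $m\equiv1\bmod m_0$, and in particular for $m=1$. Hence $|f_1(y)|\le Mq^\nu$. Together with \eqref{eq:A} and the lower bound for $\kappa_1$, this proves \eqref{eq:goal}.
\end{proof}

\section{Lower bounds and the exact exponent}\label{sec:lower}

Let $\iota$ be the automorphism $T\mapsto-T$ of $F$, with fixed field $F_0=k(T^2)$. Choose two places $u_1,u_2$ of $F_0$ that split in $F$. Let $D$ be the division algebra with invariants $1/n$ and $-1/n$ at the two places above each $u_i$, and with no other ramification. Let $K_f=\prod_{w\ne\infty}\cD_w^\times$. Then $\cX$ is compact, and Lemma \ref{lem:st} applies.

The corestriction of $D$ to $F_0$ is trivial, so $D$ has an involution $*$ that extends $\iota$ \cite[Chapter 8, \S9]{Sch}. At $\infty$ it is adjoint to a Hermitian matrix. We may compose $*$ with conjugation by a self-adjoint element of $D^\times$, and by weak approximation we can make this matrix close to $1$. We may therefore choose the identification $D_\infty=M_n(k((t)))$, and then $\cD$, so that $*$ is the involution of type (U).

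\begin{thm}\label{thm:lower}
For this quotient $\cX$ and all sufficiently large $c$, the maximum of $\norm\phi_\infty$ over the Hecke--Maass forms of type {\rm(U)} and depth at most $c$ satisfies
\[
q^{cn(n-1)/8}\ll\max_\phi\norm\phi_\infty\ll C^c\,q^{cn(n-1)/8}.
\]
\end{thm}
\begin{proof}
The upper bound is Theorem \ref{thm:upper}. For the lower bound we may assume that $c=2c'-1$ is odd. The unitary group $\mathbf U$ of $(D,*)$ is anisotropic over $F_0$. Let $\mu$ be the image in $\cX$ of the invariant probability measure on $\mathbf U(F_0)\backslash\mathbf U(\bA_{F_0})$. It is $K$-invariant, and its support is a finite union of $K$-orbits. Let $f_c$ be the $G(c)$-invariant function that represents $\mu$ on $G(c)$-invariant functions. It has integral $1$, and its support has volume $O(q^{-cn^2/2})$. Hence
\begin{equation}\label{eq:mass}
\norm{f_c}_2^2\gg q^{cn^2/2}.
\end{equation}

\emph{Passing to regular parameters.} Choose distinct $b_1,\dots,b_n\in k^\times$, and define a character of $G(c-1)/G(c)$ by
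\[
\chi(1+t^{c-1}Y)=\psi\Big(\sum_i b_iY_{ii}(0)\Big).
\]
Since $c-1$ is even, $Y(0)$ is skew-symmetric for elements of $K\cap G(c-1)$. So $\chi$ is trivial on this group. For $x$ in the support of $\mu$, the set of $g\in\GL_n(\cO)$ with $xg\in\operatorname{supp}\mu$ is a finite union of cosets of $K$. If $c$ is large, only the trivial coset meets $G(c-1)$, and this holds uniformly in $x$. The projection of $f_c$ onto the $\chi$-eigenspace therefore has absolute value $f_{c-1}$.

Let $f$ be the projection of $f_c$ onto the sum of the eigenspaces of all $\GL_n(k)$-conjugates of $\chi$. It is $K$-invariant, and $\norm f_2^2\gg q^{cn^2/2}$ by \eqref{eq:mass}. Decompose $f=\sum_\pi f_\pi$ according to automorphic representations. Each $f_\pi$ is invariant under $K$ and $G(c)$, and $\int f_\pi\,d\mu=\norm{f_\pi}_2^2$. Hence
\begin{equation}\label{eq:per}
\norm{f_\pi}_\infty/\norm{f_\pi}_2\ge\norm{f_\pi}_2\qquad\text{whenever }f_\pi\ne0 .
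\end{equation}

\emph{Counting the representations.} Suppose that $f_\pi\ne0$. Then $\pi_\infty$ contains $\chi$. By the theory of split strata \cite[\S3]{BK}, $\pi_\infty$ is a principal series representation induced from characters $\chi_i$ with $\chi_i(1+t^{c-1}a)=\psi(b_ia(0))$ for $a\in\cO$. In particular $\pi$ is not one-dimensional. So it is geometrically cuspidal; let $\sigma$ be its sheaf.

The period of $\pi$ over $\mathbf U$ is non-zero. At a place of $F_0$ that splits into unramified places $w$ and $\iota w$, the group $\mathbf U$ is $\GL_n$, embedded by $g\mapsto(g,{}^{\mathsf t}g^{-1})$. It follows that $\pi_w\simeq\pi_{\iota w}$. Such places $w$ have density one in $F$, so $\sigma^\iota\simeq\sigma$ by Chebotarev's theorem. Being irreducible, $\sigma$ extends to a representation $\sigma_0$ of the Galois group of $F_0$. Let $\pi_0$ be the corresponding cuspidal representation. It determines $\pi$, by strong multiplicity one.

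The representation $\pi_0$ is an unramified twist of Steinberg at $u_1$ and $u_2$, has depth zero at $T^2=0$, and is unramified at the other finite places. Its central character is trivial on $t^4$. At $\infty$, the characters $\chi_i$ have distinct $\iota$-invariant restrictions to $1+t^{c-1}\cO$, so each of them is fixed by $\iota$. Thus $\sigma_0$ is a sum of characters there. They are trivial on the norms of $1+t^c\cO$, that is, on $1+t^{2c'}k[[t^2]]$. Hence $\pi_{0,\infty}$ is a principal series representation. It has at least $q^{c'n(n-1)/2}$ independent vectors fixed by the principal congruence subgroup of level $t^{2c'}$.

Transfer $\pi_0$ to the division algebra over $F_0$ with invariants $\pm1/n$ at $u_1,u_2$. The fixed vectors then give functions on a finite adelic quotient, which does not depend on $\pi_0$ and has $O(q^{c'n^2})$ points. The number of $\pi$ with $f_\pi\ne0$ is therefore
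\[
\ll q^{c'n^2-c'n(n-1)/2}\ll q^{cn(n+1)/4}.
\]
It follows that $\norm{f_\pi}_2^2\gg q^{cn^2/2-cn(n+1)/4}=q^{cn(n-1)/4}$ for some $\pi$. By \eqref{eq:per}, the form $\phi=f_\pi/\norm{f_\pi}_2$ has the required size.
\end{proof}

Since $C$ depends only on $n$, Theorem \ref{thm:lower} implies \eqref{eq:sharp}.

\begin{thebibliography}{99}
\bibitem{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.
\bibitem{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, \emph{Depth and the local Langlands correspondence}, arXiv:1311.1606.
\bibitem{BR} A. I. Badulescu, Ph. Roche, \emph{Global Jacquet--Langlands correspondence for division algebras in characteristic $p$}, Int. Math. Res. Not. (2017).
\bibitem{Ba} O. Barrett, \emph{The singular support of an $\ell$-adic sheaf}, arXiv:2309.02587.
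\bibitem{Be} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BZ} J. Bernstein, A. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a local non-Archimedean field}, Russian Math. Surveys 31 (1976).
\bibitem{BHMM} V. Blomer, G. Harcos, P. Maga, D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for $\GL(n)$ and generalized spherical functions}, arXiv:2609.19121.
\bibitem{BHM} V. Blomer, G. Harcos, D. Mili\'cevi\'c, \emph{Bounds for eigenforms on arithmetic hyperbolic $3$-manifolds}, Duke Math. J. 165 (2016).
\bibitem{BM} V. Blomer, P. Maga, \emph{Subconvexity for sup-norms of cusp forms on $\mathrm{PGL}(n)$}, Selecta Math. 22 (2016).
\bibitem{BrM} F. Brumley, S. Marshall, \emph{Lower bounds for Maass forms on semisimple groups}, Compos. Math. 156 (2020).
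\bibitem{BK} C. Bushnell, P. Kutzko, \emph{Semisimple types in $\GL_n$}, Compos. Math. 119 (1999).
\bibitem{CL} P.-H. Chaudouard, G. Laumon, \emph{Un th\'eor\`eme du support pour la fibration de Hitchin}, Ann. Inst. Fourier 66 (2016).
\bibitem{Gi} N. Gillman, \emph{Explicit subconvexity savings for sup-norms of cusp forms on $\mathrm{PGL}_n(\mathbb R)$}, arXiv:1904.12554.
\bibitem{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).
\bibitem{Hu} Y. Hu, \emph{Sup norm on $\mathrm{PGL}_n$ in depth aspect}, arXiv:1809.00617.
\bibitem{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem{K1} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).
\bibitem{K2} N. Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Studies 159, 2005.
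\bibitem{KS} I. Khayutin, R. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem I}, arXiv:2009.07194.
\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{LO} E. Lapid, O. Offen, \emph{Compact unitary periods}, Compos. Math. 143 (2007).
\bibitem{Lau} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).
\bibitem{LRS} G. Laumon, M. Rapoport, U. Stuhler, \emph{$\mathcal D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. 113 (1993).
\bibitem{MZ} P. Maga, G. Z\'abr\'adi, \emph{The sup-norm problem for automorphic cusp forms of $\mathrm{PGL}(n,\Z[i])$}, arXiv:2301.04405.
\bibitem{Ma} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.
\bibitem{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989); \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
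\bibitem{NY} D. Nadler, Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).
\bibitem{RW} P. Ramacher, S. Wakatsuki, \emph{Subconvex bounds for Hecke--Maass forms on compact arithmetic quotients of semisimple Lie groups}, Math. Z. 298 (2021).
\bibitem{RS} Z. Rudnick, P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).
\bibitem{S1} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).
\bibitem{S2} T. Saito, \emph{Characteristic cycle of the exterior product of constructible sheaves}, Manuscripta Math. 154 (2017).
\bibitem{Sar} P. Sarnak, \emph{Letter to Morawetz}, 2004.
\bibitem{Saw} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\mathbb F_q(T))$ with squarefree level}, arXiv:1907.08098.
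\bibitem{SFFK} W. Sawin, A. Forey, J. Fres\'an, E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).
\bibitem{Sch} W. Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.
\bibitem{UYZ} N. Umezaki, E. Yang, Y. Zhao, \emph{Characteristic class and the $\varepsilon$-factor of an \'etale sheaf}, Trans. Amer. Math. Soc. 373 (2020).
\end{thebibliography}
\end{document}
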